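\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{\textbf{Step #1}}:}

\begin{document}

\title{The Eells--Sampson Theorem under Rough Multiplicative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the harmonic map heat flow from a closed Riemannian manifold of any dimension into a closed manifold of nonpositive curvature, perturbed by a multiplicative noise which is smooth in space and rough in time. We prove that every smooth initial map has a global smooth evolution whenever the flow generated by the noise is $\alpha$-H\"older in time with $\alpha>1/4$. The noise fields need not be small, commuting or Killing. The proof compares the solution with noiseless flows at all scales, using a sewing estimate for the squared distance and the regularising effect of convex gradient flows. For Brownian motion, and for fractional Brownian motion with Hurst parameter $H\in(1/4,1/2)$, we obtain global solutions for all initial maps outside one null set, a Wong--Zakai theorem and a large deviation principle. Finally, for every $\alpha<1/4$ we construct an $\alpha$-H\"older rough path for which a loop in a flat torus blows up in finite time. The exponent $1/4$ is therefore sharp.
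\end{abstract}

\section{Introduction}

Fields with values in a curved space, such as the magnetisation of a ferromagnet, relax by lowering their Dirichlet energy while being shaken by thermal fluctuations. Without fluctuations the basic model is the harmonic map heat flow $\partial_tu=\tau(u)$. Here $u_t:M\to N$ is a map between closed Riemannian manifolds and $\tau(u)$ is its tension field. Eells and Sampson \cite{ES} proved that this flow stays smooth for all time when $N$ has nonpositive sectional curvature. For other targets it can become singular, already when $M$ is a surface (\cite{CDY}).

Less is known in the presence of noise. For loops, Funaki \cite{Fu} constructed solutions with spatially smooth noise, and Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ} constructed local solutions with space-time white noise. Gussetti and Hocquet \cite{GH} gave a pathwise theory, with large deviations, for the sphere-valued Landau--Lifshitz--Gilbert equation in one dimension. In two dimensions, again for the sphere, Hocquet obtained weak solutions of Struwe's type (\cite{Ho1}) and showed that singularities can occur (\cite{Ho2}). It is natural to ask whether nonpositive curvature still prevents singularities. Recently Sritharan \cite[Open problem 7]{Sr} asked for global existence and a large deviation principle when $\dim M=2$, the target is nonpositively curved and the noise is given by Killing fields. We prove both in every dimension and for arbitrary smooth noise fields, and we determine how rough in time the noise may be.

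The equation is
\begin{equation}\label{eq:main}
du_t=\tau(u_t)\,dt+\sum_{i=1}^kV_i(x,u_t)\circ dW^i_t,\qquad u_0\in C^\infty(M,N),
\end{equation}
where $V_i(x,y)\in T_yN$ is smooth in $(x,y)\in M\times N$, and $W$ is a Brownian motion or a geometric rough path. As in the method of Doss and Sussmann (\cite{Do},\cite{Su}), the noise will enter only through the flow $\Phi_t(x,\cdot)$ of $dy=\sum_iV_i(x,y)\circ dW^i$. We therefore take that flow as the datum.

\begin{defi}\label{def}
A driving flow is a continuous path $t\mapsto\Phi_t\in C^\infty(M\times N,N)$, $t\geq0$, such that $\Phi_0(x,y)=y$ and each $\Phi_t(x,\cdot)$ is a diffeomorphism of $N$. For $s,t\ge0$ put $\Phi_{s,t}(x,\cdot)=\Phi_t(x,\cdot)\circ\Phi_s(x,\cdot)^{-1}$, and for $f:M\to N$ write $\Phi_{s,t}f$ for the map $x\mapsto\Phi_{s,t}(x,f(x))$. A solution driven by $\Phi$ is a continuous path $t\mapsto u_t\in C^\infty(M,N)$ such that $v_t=\Phi_{t,0}u_t$ is continuously differentiable in $t$ and
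\begin{equation}\label{eq:def}
D_y\Phi_t(x,v_t)\,\partial_tv_t=\tau(u_t).
\end{equation}
\end{defi}

For smooth $W$ this is (\ref{eq:main}) by the chain rule, and for Brownian $W$ it is the Stratonovich equation (Theorem \ref{thm:gauss}). We embed $N$ isometrically in some $\R^\nu$ and measure roughness as follows.
\medskip

\noindent\textbf{Condition (H$_\alpha$).} For every $T>0$ there is $K<\infty$ such that
\begin{equation}\label{eq:H}
\|\Phi_{s,t}-\Phi_0\|_{C^2(M\times N,\R^\nu)}\leq K|t-s|^\alpha\qquad\text{for all }s,t\in[0,T].
\end{equation}

Our main result is that for nonpositively curved $N$ all solutions are global if $\alpha>1/4$ (Theorem \ref{thm:main}), and that this is false for every $\alpha<1/4$ (Theorem \ref{thm:blow}). We do not decide the endpoint $\alpha=1/4$, and we do not study the behaviour as $t\to\infty$.

If the $V_i$ are Killing fields independent of $x$, then $\Phi_t$ is an isometry and (\ref{eq:def}) is the noiseless flow. In general (\ref{eq:def}) contains an extra term which is quadratic in the gradient and has no sign, so the Bochner argument of \cite{ES} does not apply to it. For Brownian noise one could use It\^o's formula and take expectations. That treats one initial map at a time, and it is not available for fractional noise. Pathwise bounds are delicate even when $N$ is flat, so that (\ref{eq:main}) is a semilinear rough heat system (\cite{GT},\cite{DGT}). The global results of \cite{DGT},\cite{HN} require bounds on the noise coefficient as a map between function spaces, which composition operators do not satisfy in general. The comparison arguments of \cite{LS} are restricted to scalar equations.

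We use the curvature only through noiseless solutions. Let $L$ bound the gradient of $u$ on a short time interval. Below the time scale $L^{-2}$ the extra term is a small perturbation. Above it, we compare $u$ with the noiseless flows started from its earlier values. The regularising effect of convex gradient flows (\cite{Br}) then shows that, up to the motion of $\Phi$, the solution is H\"older in time of order $\frac12+\alpha$, with a constant \emph{linear} in $L$. The comparison itself rests on Young's argument \cite{Yo}, in the form of the sewing lemma \cite{Gu}, and needs $(\frac12+\alpha)+\alpha>1$. This is the source of the exponent $1/4$. The comparison errors are summable over dyadic scales, which gives back a bound on $L$.

Several of these ideas have a history. Sewing was applied to energy estimates for rough PDEs in \cite{DGHT}. A splitting of scales that depends on the size of the solution was used for the generalised parabolic Anderson model in \cite{CFW}. Deriving a Lipschitz bound from approximation at all scales above a microscopic one is familiar from homogenisation (\cite{AL},\cite{AS}).

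\section{Preliminaries and the equivalence of the noisy flow and a parabolic system}

Throughout, $M$ and $N$ are closed and connected, and $n=\dim M$. We write $\nabla f$ for the differential of a map $f$, and $P_t=e^{t\Delta}$ for the heat semigroup of $M$, with kernel $p_t$. If $\pi$ is the nearest point projection onto $N$, then
\begin{equation}\label{eq:tau}
\tau(f)=\Delta f-\tr D^2\pi(f)(\nabla f,\nabla f).
\end{equation}
The time $0$ has no special role in Definition \ref{def}, as the first lemma shows.

\begin{lem}[Equivalence]\label{lem:equiv}
Fix $s\ge0$. A continuous path $u$ in $C^\infty(M,N)$ is a solution driven by $\Phi$ if and only if $v^s_t:=\Phi_{t,s}u_t$ is a classical solution of
\begin{equation}\label{eq:v}
\partial_tv^s_t=\tau(v^s_t)+g_{s,t}(x,v^s_t,\nabla v^s_t),
\end{equation}
where, for a map $f$ with graph $F=(\mathrm{id},f):M\to M\times N$,
\[
g_{s,t}(x,f,\nabla f)=(D_y\Phi_{s,t})^{-1}\tr\,(\operatorname{Hess}\Phi_{s,t})(\nabla F,\nabla F)\in T_fN .
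\]
If (\ref{eq:H}) holds and $T\le1$, then for $s,t\in[0,T]$,
\begin{equation}\label{eq:g}
|g_{s,t}(x,f,\nabla f)|\leq C|t-s|^\alpha(1+|\nabla f|^2),\qquad C=C(M,N,K).
\end{equation}
\end{lem}

\begin{proof}
We have $v^s_t=\Phi_{0,s}v_t$ and $u_t=\Phi_{s,t}v^s_t$. So (\ref{eq:def}) is equivalent to $D_y\Phi_{s,t}\,\partial_tv_t^s=\tau(\Phi_{s,t}v^s_t)$. Since $\tau(F)=(0,\tau(f))$, the composition formula for tension fields gives
\[
\tau(\Phi_{s,t}f)=D_y\Phi_{s,t}\,\tau(f)+\tr\,(\operatorname{Hess}\Phi_{s,t})(\nabla F,\nabla F),
\]
which proves (\ref{eq:v}). The Hessian of a map into $N$ is the tangential part of its Hessian as a map into $\R^\nu$, and it vanishes for the projection $\Phi_0$. Hence $|\operatorname{Hess}\Phi_{s,t}|\le C|t-s|^\alpha$. Finally, $(D_y\Phi_{s,t})^{-1}$ is a value of $D_y\Phi_{t,s}$, so it is bounded.
\end{proof}

The local theory of (\ref{eq:v}) needs neither curvature nor H\"older assumptions. We give the standard argument in the Appendix.

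\begin{lem}[Local solutions]\label{lem:local}
For every driving flow $\Phi$ and every $u_0\in C^\infty(M,N)$ there is a unique maximal solution, defined on an interval $[0,T_*)$. If $T_*<\infty$, then $\sup_{t<T_*}\|\nabla u_t\|_\infty=\infty$. Suppose that $T<T_*$, that $u_0^j\to u_0$ in $C^\infty$, and that driving flows $\Phi^j$ converge to $\Phi$ in $C([0,T];C^\infty)$. Then the corresponding solutions exist on $[0,T]$ for large $j$ and converge to $u$ in $C([0,T];C^\infty)$.
\end{lem}

\section{Nonpositive curvature: convexity and the regularising effect}

In this section and the next, $N$ has nonpositive sectional curvature.

Fix a lift of $u_0$ to the universal covers $\widetilde M\to\widetilde N$. It is equivariant under a homomorphism $\pi_1(M)\to\pi_1(N)$. Let $\mathcal E$ be the set of smooth maps with the same equivariance. We lift $u_t$ and $\Phi_t$ continuously in $t$, keeping $\Phi_0(x,y)=y$. Then $u_t\in\mathcal E$, and the lifted maps $\Phi_{s,t}$ act on $\mathcal E$. From now on $d$ is the distance of $\widetilde N$. For $f,f'\in\mathcal E$ the function $d(f,f')$ descends to $M$.

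We recall three facts about $\widetilde N$ (\cite{SY},\cite{Jo}).
\begin{itemize}
\item[(G1)] The function $\frac12d^2$ is smooth on $\widetilde N\times\widetilde N$, and its Hessian at a tangent vector $(X,Y)$ is at least $(|X|-|Y|)^2$.
\item[(G2)] We have $\nabla_z\frac12d^2(y,z)=-\exp_z^{-1}y$, and this is $1$-Lipschitz in $y$. Since the curvature is bounded below, the Hessian of $d^2(\cdot,z)$ at $y$ has norm at most $C(1+d(y,z))$.
\item[(G3)] At each point of $M$, $|\nabla f|^2$ is convex along geodesic homotopies in $\mathcal E$.
\end{itemize}
A \emph{noiseless flow} is a smooth solution of $\partial_rw=\tau(w)$ in $\mathcal E$. By \cite{ES} and \cite{Ha}, it exists for all time from any smooth map and satisfies
\begin{equation}\label{eq:bochner}
(\partial_r-\Delta)|\nabla w|^2\leq\kappa_0|\nabla w|^2,\qquad(\partial_r-\Delta)|\tau(w)|^2\leq0,
\end{equation}
where $\kappa_0\ge0$ depends only on $M$.

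We shall localise with weights. Embed $M$ isometrically in a Euclidean space. For $x_0\in M$ and $0<R\leq1$, let $\varphi=\varphi_{x_0,R}$ be the probability density on $M$ proportional to $(1+|x-x_0|^2/R^2)^{-n}$. The normalising factor is comparable to $R^{-n}$. Differentiation and the Gaussian upper bound for the heat kernel give
\begin{equation}\label{eq:weight}
|\nabla\varphi|\leq CR^{-1}\varphi,\qquad|\Delta\varphi|\leq CR^{-2}\varphi,\qquad p_t(x_0,\cdot)\leq C\varphi\quad\text{for }R^2/4\leq t\leq R^2,
\end{equation}
with $C=C(M)$. Let $\|\cdot\|_\varphi$ be the norm of $L^2(\varphi\,dx)$, and define a metric on $\mathcal E$ by
\[
D(f,f')=\|d(f,f')\|_\varphi .
\]

\begin{lem}\label{lem:two}
Let $w$ be a noiseless flow, and let $y$ be a classical solution in $\mathcal E$ of $\partial_ry=\tau(y)+g$ on $[s,t]$. Then
\begin{equation}\label{eq:two}
\frac{d}{dr}D(y,w)^2+2\big\||\nabla y|-|\nabla w|\big\|_\varphi^2\leq CR^{-2}D(y,w)^2+2\|g\|_\infty D(y,w).
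\end{equation}
If $y_s=w_s$, then $d(y,w)\leq2(t-s)\sup|g|$ on $[s,t]\times M$.
\end{lem}

\begin{proof}
The chain rule and (G1), summed over an orthonormal frame of $M$, give
\[
(\partial_r-\Delta)\,d^2(y,w)\leq-2(|\nabla y|-|\nabla w|)^2+2d(y,w)|g| .
\]
Integrating against $\varphi$ gives (\ref{eq:two}). If $y_s=w_s$, the maximum principle gives $\sup d^2\leq2(t-s)\sup d\cdot\sup|g|$.
\end{proof}

The next lemma is a weighted form of Br\'ezis' regularising effect \cite{Br}. It bounds the speed of a noiseless flow by the distance that the flow has moved.

\begin{lem}\label{lem:reg}
Let $0<\ell\leq R^2$, and let $w$ be a noiseless flow on $[0,\ell]$ with $|\nabla w|\leq L$. Put $\omega=\sup_{r\leq\ell}D(w_r,w_0)$. Then, with $C=C(M)$,
\begin{equation}\label{eq:reg}
\omega\leq CL\sqrt\ell,\qquad\|\tau(w_\ell)\|_\varphi\leq C\Big(\frac\omega\ell+\frac LR\Big).
\end{equation}
\end{lem}

\begin{proof}
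Put $\lambda(r)=\|\tau(w_r)\|_\varphi$ and $E(f)=\frac12\|\nabla f\|_\varphi^2$. The first variation of $E$ at $f$ in a direction $\xi$ is $-\int\langle\tau(f)+\nabla f\cdot\nabla\log\varphi,\xi\rangle\varphi\,dx$. By (\ref{eq:weight}),
\begin{equation}\label{eq:en}
\frac d{dr}E(w_r)\leq-\tfrac12\lambda(r)^2+CL^2R^{-2}.
\end{equation}
Thus $\int_0^\ell\lambda^2\leq CL^2$. Since $\omega\le\int_0^\ell\lambda$, the first inequality follows.

By (G3), $E$ lies above its tangent along the geodesic homotopy from $w_{r/2}$ to $w_r$. Hence
\[
E(w_{r/2})-E(w_r)\leq2\omega\big(\lambda(r/2)+CL/R\big).
\]
By (\ref{eq:bochner}) and (\ref{eq:weight}), $(\lambda^2)'\leq CR^{-2}\lambda^2$, so $\lambda(r)\leq C\lambda(q)$ for $q\leq r\le\ell$. Combining these two facts with (\ref{eq:en}), we get
\[
r\lambda(r)^2\leq C\int_{r/2}^r\lambda^2\leq C\omega\big(\lambda(r/2)+L/R\big)+CrL^2R^{-2}.
\]
Multiply by $r$ and put $Z=\sup_{r\leq\ell}r\lambda(r)<\infty$. Then $Z^2\leq C\omega(Z+\ell L/R)+C(\ell L/R)^2$, so $Z\leq C(\omega+\ell L/R)$.
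\end{proof}

\section{The existence of global smooth solutions}

By Lemma \ref{lem:local}, it remains to bound the gradient. We first do so on an interval whose length does not depend on the solution.

\begin{prop}\label{prop}
Let $\frac14<\alpha<\frac12$ and $K<\infty$. There are $T_0\in(0,1]$ and $C<\infty$, depending only on $M,N,\alpha,K$, with the following property. If $T\leq T_0$, the driving flow satisfies (\ref{eq:H}) on $[0,T]$, and $u$ is a solution on $[0,T]$, then
\[
\sup_{t\leq T}\|\nabla u_t\|_\infty\leq C\big(1+\|\nabla u_0\|_\infty+\|\tau(u_0)\|_\infty\big).
\]
\end{prop}

We prepare the proof with two lemmas. Until its end, constants $C$ depend only on $M,N,\alpha,K$. We take $T_0$ so small that each curve $t\mapsto\Phi_{s,t}(x,y)$ in $N$ stays within half the injectivity radius of $y$. Then (\ref{eq:H}) passes to the cover in the form
\begin{equation}\label{eq:lift}
d(\Phi_{s,t}(x,y),y)+|D_y\Phi_{s,t}(x,y)-\Pi|\leq C|t-s|^\alpha,
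\end{equation}
where $\Pi$ is parallel transport along the geodesic from $y$ to $\Phi_{s,t}(x,y)$. In particular each $\Phi_{s,t}$ is $C$-Lipschitz for $D$. Put
\[
L=1+\|\tau(u_0)\|_\infty+\sup_{t\leq T}\|\nabla u_t\|_\infty,\qquad\gamma=\tfrac12+\alpha .
\]
Note that $\gamma<1<\alpha+\gamma$. Recall that $v^s_t=\Phi_{t,s}u_t$, and let $(w^s_t)_{t\ge s}$ be the noiseless flow with $w^s_s=u_s$. By (\ref{eq:H}) and (\ref{eq:bochner}), the gradients of $v^s_t$ and $w^s_t$ are at most $CL$ for times in $[0,T]$.

Fix a weight $\varphi_{x_0,R}$. Call a pair $(s,t)$ \emph{admissible} if $0\leq s<t\leq T$ and $t-s\leq R^2$. Define
\[
L_R=LR^{-2\alpha},\qquad Q=L_R+\sup_{(s,t)\text{ admissible}}\frac{D(v^s_t,u_s)+D(w^s_t,u_s)}{(t-s)^\gamma}.
\]
The number $Q$ is finite, because $\partial_tv^s$ and $\partial_tw^s$ are bounded uniformly in $s$ by (\ref{eq:v}) and (\ref{eq:bochner}). For $\ell\leq R^2$ we have $L/R\leq L_R\ell^{\gamma-1}$. So Lemma \ref{lem:reg} gives
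\begin{equation}\label{eq:speed}
\|\tau(w^s_t)\|_\varphi\leq CQ(t-s)^{\gamma-1}\qquad\text{for admissible }(s,t).
\end{equation}
Integrating this, and using $u_q=\Phi_{r,q}v^r_q$, we get for admissible $(s,t)$ and $s\leq r\leq q\leq t$,
\begin{equation}\label{eq:incr}
D(w^s_r,w^s_q)+D(\Phi_{r,q}u_r,u_q)\leq CQ(q-r)^\gamma.
\end{equation}

\begin{lem}[Comparison]\label{lem:comp}
Let $0\le s<t\le T$ and $\ell=t-s$. Then
\begin{equation}\label{eq:short}
\|d(v^s_t,w^s_t)\|_\infty\leq CL^2\ell^{1+\alpha}.
\end{equation}
If $(s,t)$ is admissible, then with $\Omega=Q\ell^\gamma$,
\begin{equation}\label{eq:long}
D(u_t,w^s_t)\leq C\big(\ell^\alpha+(\ell^\alpha\Omega)^{1/2}+\ell^{\alpha/2}\Omega\big).
\end{equation}
\end{lem}

\begin{proof}
Estimate (\ref{eq:short}) follows from Lemmas \ref{lem:equiv} and \ref{lem:two}. For (\ref{eq:long}), write $w=w^s$ and, for $s\leq r\leq r'\leq t$,
\[
G_r=D(u_r,w_r)^2,\qquad Y=\sup_{s\le r\le t}\sqrt{G_r},\qquad A_{r,r'}=D(\Phi_{r,r'}u_r,w_r)^2-G_r .
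\]

\step1 We separate the contribution of the noise. The path $y_q=v^{r'}_q$, $q\in[r,r']$, starts at $\Phi_{r,r'}u_r$ and ends at $u_{r'}$. It solves (\ref{eq:v}) with $|g|\leq CL^2(r'-r)^\alpha$, and $D(y_q,u_q)\leq C(r'-r)^\alpha$. So (\ref{eq:two}) gives
\[
G_{r'}-G_r\leq A_{r,r'}+CR^{-2}\int_r^{r'}G_q\,dq+C'(r'-r)^{1+\alpha}.
\]
Here $C'$ may depend on $L,R,Y$, but not on $r,r'$. Fix $t'\in(s,t]$, and let $\Sigma_j$ be the sum of $A$ over the partition of $[s,t']$ into $2^j$ equal intervals. Sum the last inequality over this partition and let $j\to\infty$. The terms with $C'$ vanish in the limit, and $G_s=0$, so
\begin{equation}\label{eq:G}
G_{t'}\leq\sup_j\Sigma_j+CR^{-2}\int_s^{t'}G_q\,dq .
\end{equation}

\step2 We show that $A$ is almost additive. For $r\leq q\leq r'$ put
\[
\Psi(x,y,z)=d^2(\Phi_{q,r'}(x,y),z)-d^2(y,z).
\]
Since $\Phi_{r,r'}u_r=\Phi_{q,r'}\Phi_{r,q}u_r$,
\[
A_{r,r'}-A_{r,q}-A_{q,r'}=\int_M\big[\Psi(x,\Phi_{r,q}u_r,w_r)-\Psi(x,u_q,w_q)\big]\varphi\,dx.
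\]
We claim that
\begin{equation}\label{eq:Psi}
|\nabla_z\Psi|\leq C(r'-q)^\alpha,\qquad|\nabla_y\Psi|\leq C(r'-q)^\alpha(1+d(y,z)).
\end{equation}
The first bound follows from (\ref{eq:lift}) and the Lipschitz property in (G2). For the second, put $\rho=d^2(\cdot,z)$ and $y'=\Phi_{q,r'}(x,y)$. For a unit vector $X$ at $y$,
\[
\langle\nabla_y\Psi,X\rangle=\langle\nabla\rho(y'),(D_y\Phi_{q,r'}-\Pi)X\rangle+\langle\Pi^{-1}\nabla\rho(y')-\nabla\rho(y),X\rangle .
\]
Now use (\ref{eq:lift}), with $|\nabla\rho|=2d(\cdot,z)$ for the first term and the Hessian bound in (G2) for the second.

We first move $z$ from $w_r$ to $w_q$, and then $y$ from $\Phi_{r,q}u_r$ to $u_q$, each along a geodesic. With $e=d(\Phi_{r,q}u_r,u_q)$, (\ref{eq:Psi}) bounds the bracket in the integral above by
\[
C(r'-q)^\alpha\big[d(w_r,w_q)+\big(1+d(u_q,w_q)+e\big)e\big].
\]
The Cauchy--Schwarz inequality and (\ref{eq:incr}) therefore give
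\begin{equation}\label{eq:dA}
|A_{r,r'}-A_{r,q}-A_{q,r'}|\leq C(1+Y+\Omega)\,Q\,(r'-r)^{\alpha+\gamma}.
\end{equation}

\step3 We sum over dyadic scales. We have $\Sigma_0=D(\Phi_{s,t'}u_s,u_s)^2\leq C\ell^{2\alpha}$, and by (\ref{eq:dA}),
\[
|\Sigma_{j+1}-\Sigma_j|\leq C2^{-j(\alpha+\gamma-1)}(1+Y+\Omega)\,\Omega\,\ell^\alpha .
\]
This is summable because $\alpha+\gamma>1$. Since $\ell\leq R^2$, Gronwall's inequality in (\ref{eq:G}) yields
\[
Y^2\leq C\ell^{2\alpha}+C\ell^\alpha\Omega(1+Y+\Omega).
\]
We absorb the term containing $Y$ into the left side and use $\ell\leq1$. This gives (\ref{eq:long}).
\end{proof}

\begin{lem}[Regularity in time]\label{lem:time}
If $T_0$ is small enough, depending only on $M,N,\alpha,K$, then $Q\leq CL_R$ for every weight $\varphi_{x_0,R}$.
\end{lem}

\begin{proof}
We first show that for all admissible pairs
\begin{equation}\label{eq:Theta}
D(v^s_t,w^s_t)\leq\Theta(t-s)^\gamma,\qquad\Theta:=C\big(\sqrt{L_RQ}+T^{\alpha/2}Q\big).
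\end{equation}
Put $\ell=t-s$ and note that $L\leq L_R\leq Q$. If $\ell\leq L^{-2}$, then $L^2\ell^{1+\alpha}\leq L\ell^\gamma$, and (\ref{eq:Theta}) follows from (\ref{eq:short}). If $\ell\geq L^{-2}$, then $\ell^\alpha\leq L\ell^\gamma$, and it follows from (\ref{eq:long}) and $D(v^s_t,u_t)\leq C\ell^\alpha$.

Let $J\geq1$ be a number to be chosen, and let $C_J$ denote constants which may also depend on $J$. We claim that
\begin{equation}\label{eq:claim}
D(v^s_t,u_s)\leq\big(CJ^{\gamma-1}Q+C_J(\Theta+L_R)\big)\ell^\gamma .
\end{equation}
Suppose first that $(J+1)\ell>R^2$. The first inequality in (\ref{eq:reg}) gives
\[
D(w^s_t,u_s)\leq CL\ell^{-\alpha}\ell^\gamma\leq C_JL_R\ell^\gamma,
\]
and (\ref{eq:claim}) follows from (\ref{eq:Theta}).

Suppose now that $(J+1)\ell\leq R^2$, and put $\sigma=\max\{s-J\ell,0\}$. The pair $(\sigma,t)$ is admissible. Since $v^s_t=\Phi_{\sigma,s}v^\sigma_t$ and $u_s=\Phi_{\sigma,s}v^\sigma_s$, two applications of (\ref{eq:Theta}) give
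\[
D(v^s_t,u_s)\leq CD(v^\sigma_t,v^\sigma_s)\leq C_J\Theta\ell^\gamma+C\int_s^t\|\tau(w^\sigma_r)\|_\varphi\,dr .
\]
If $\sigma=s-J\ell$, the integrand is at most $CQ(J\ell)^{\gamma-1}$ by (\ref{eq:speed}). If $\sigma=0$, it is at most $\|\tau(u_0)\|_\infty\leq L$ by (\ref{eq:bochner}). This proves (\ref{eq:claim}).

By (\ref{eq:Theta}), $D(w^s_t,u_s)$ also satisfies a bound of the form (\ref{eq:claim}). Taking the supremum over admissible pairs, we obtain
\[
Q\leq CJ^{\gamma-1}Q+C_J\big(\sqrt{L_RQ}+T^{\alpha/2}Q\big).
\]
Choose $J$ with $CJ^{\gamma-1}\leq\frac14$, and then $T_0$ with $C_JT_0^{\alpha/2}\leq\frac14$. As $Q$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
\step1 We treat the scales below $L^{-2}$. Let $0\le s\le t\le T$ with $\ell=t-s\leq c_1L^{-2}$, where $c_1\leq1$ is to be chosen. Consider $z=v^s-w^s$ on $[s,t]$ as a function with values in $\R^\nu$. It vanishes at time $s$, and $|z|\leq C\ell^\alpha$ by (\ref{eq:short}). From (\ref{eq:tau})--(\ref{eq:g}),
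\[
|(\partial_r-\Delta)z|\leq CL|\nabla z|+CL^2\ell^\alpha .
\]
Since $\|\nabla P_rf\|_\infty\leq Cr^{-1/2}\|f\|_\infty$, Duhamel's formula gives
\[
\sup|\nabla z|\leq C\sqrt{c_1}\,\big(\sup|\nabla z|+L\ell^\alpha\big),
\]
with $C$ independent of $c_1$. Fix $c_1$ so that $C\sqrt{c_1}\leq\frac12$. Then $\sup|\nabla z|\le L\ell^\alpha$. As $u_t=\Phi_{s,t}v^s_t$, we conclude that
\begin{equation}\label{eq:micro}
\|\nabla u_t\|_\infty\leq C\big(1+\|\nabla w^s_t\|_\infty+LT^\alpha\big)\qquad\text{if }0\le t-s\leq c_1L^{-2}.
\end{equation}

\step2 We pass from one larger scale to the next. For $0<\ell\le T$ define
\[
\Lambda(\ell)=\sup\big\{\|\nabla w^s_t\|_\infty^2:\ 0\leq s\leq t\leq T,\text{ and }t-s\geq\ell\text{ or }s=0\big\}.
\]
We claim that
\begin{equation}\label{eq:rec}
\Lambda(\ell/2)\leq e^{\kappa_0\ell}\Lambda(\ell)+CL^2\ell^{\alpha/2}\qquad\text{if }c_1L^{-2}\leq\ell\leq T .
\end{equation}
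Only pairs with $s>0$ and $\ell/2\leq t-s<\ell$ need to be considered. Fix such a pair and a point $x_0\in M$, and use the weight $\varphi_{x_0,R}$ with $R=\sqrt\ell$. Put $\sigma=\max\{s-\ell,0\}$, so that $(\sigma,s)$ is admissible. By Lemma \ref{lem:time}, $Q(s-\sigma)^\gamma\leq CLR$. Since $LR\geq\sqrt{c_1}$, (\ref{eq:long}) gives
\[
D(w^s_s,w^\sigma_s)=D(u_s,w^\sigma_s)\leq C\big(R^{2\alpha}+R^\alpha\sqrt{LR}+R^\alpha LR\big)\leq CLR^{1+\alpha}.
\]
Apply (\ref{eq:two}) with $g=0$ to the two noiseless flows $w^s$ and $w^\sigma$ on $[s,s+\ell/4]$. With Gronwall's inequality this yields
\[
\int_s^{s+\ell/4}\big\||\nabla w^s_r|-|\nabla w^\sigma_r|\big\|_\varphi^2\,dr\leq CL^2R^{2+2\alpha}.
\]
So there is $r\in[s,s+\ell/4]$ with $\big\||\nabla w^s_r|-|\nabla w^\sigma_r|\big\|_\varphi\leq CLR^\alpha$. At this time $|\nabla w^\sigma_r|^2\leq\Lambda(\ell)$, and both gradients are at most $CL$. Hence
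\[
|\nabla w^s_r|^2\leq\Lambda(\ell)+CL\,\big||\nabla w^s_r|-|\nabla w^\sigma_r|\big| .
\]
Since $R^2/4\leq t-r\leq R^2$, (\ref{eq:bochner}) and (\ref{eq:weight}) give
\[
|\nabla w^s_t|^2(x_0)\leq e^{\kappa_0\ell}\int_Mp_{t-r}(x_0,x)|\nabla w^s_r|^2\,dx\leq e^{\kappa_0\ell}\Lambda(\ell)+CL^2R^\alpha .
\]
This proves (\ref{eq:rec}).

\step3 We iterate. By (\ref{eq:bochner}), $\Lambda(T)\leq e^{\kappa_0}\|\nabla u_0\|_\infty^2$. Let $\ell_*$ be the first of the numbers $T,T/2,T/4,\dots$ which is at most $c_1L^{-2}$. We apply (\ref{eq:rec}) to all the earlier ones and sum two geometric series. This gives
\[
\Lambda(\ell_*)\leq C\|\nabla u_0\|_\infty^2+CL^2T^{\alpha/2}.
\]
For $t\le T$ we now use (\ref{eq:micro}) with $s=\max\{t-\ell_*,0\}$, and obtain
\[
L\leq C\big(1+\|\nabla u_0\|_\infty+\|\tau(u_0)\|_\infty\big)+CT^{\alpha/4}L .
\]
Decreasing $T_0$ once more, we absorb the last term.
\end{proof}

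\begin{thm}[Global existence]\label{thm:main}
Let $M$ and $N$ be closed Riemannian manifolds, and let $N$ have nonpositive sectional curvature. Let $\Phi$ be a driving flow satisfying Condition (H$_\alpha$) with $\alpha>\frac14$. Then for every $u_0\in C^\infty(M,N)$ there is a unique solution $u\in C([0,\infty);C^\infty(M,N))$. On each bounded time interval it depends continuously on $(u_0,\Phi)$ in the sense of Lemma \ref{lem:local}.
\end{thm}

\begin{proof}
We may decrease $\alpha$ so that $\frac14<\alpha<\frac12$. Suppose that $T_*<\infty$. Let $K$ be the constant in (\ref{eq:H}) for $[0,T_*]$, let $T_0$ be given by Proposition \ref{prop}, and put $s=\max\{T_*-T_0,0\}$. By Lemma \ref{lem:equiv}, $t\mapsto u_{s+t}$ is a solution driven by $t\mapsto\Phi_{s,s+t}$, and this flow satisfies (\ref{eq:H}) on $[0,T_*-s]$ with the same $K$. The proposition bounds $\|\nabla u_t\|_\infty$ on $[s,T]$ uniformly in $T<T_*$. This contradicts Lemma \ref{lem:local}, which also gives the other assertions.
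\end{proof}

\begin{rmk}
No expansion in iterated integrals of the noise was used. The identity $\Phi_{r,r'}=\Phi_{q,r'}\Phi_{r,q}$ takes its place in Lemma \ref{lem:comp}. In particular, the theorem does not require $\Phi$ to be generated by finitely many vector fields.
\end{rmk}

\section{Applications and examples}

First we return to equation (\ref{eq:main}). We use the following results of rough path theory.
\begin{itemize}
\item[(R1)] A differential equation on a Euclidean space with smooth compactly supported vector fields, driven by a geometric $\alpha$-H\"older rough path $\mathbf W$ on $[0,T]$, generates a flow of smooth diffeomorphisms. The flow and all its spatial derivatives are continuous in $(t,\mathbf W)$, uniformly in space. Increments of solutions are at most $C|t-s|^\alpha$, uniformly in the starting point (\cite[Chapters 10, 11]{FV}).
\item[(R2)] Let $W$ be a fractional Brownian motion in $\R^k$ with Hurst parameter $H\in(\frac14,\frac12]$ and Cameron--Martin space $\mathcal H$, and let $\frac14<\alpha<H$. The lifts of its dyadic piecewise linear interpolations converge in probability, in the $\alpha$-H\"older rough path metric on $[0,T]$, to a geometric rough path $\mathbf W$. As $\varepsilon\to0$, the lifts of $\varepsilon W$ satisfy a large deviation principle with speed $\varepsilon^{-2}$. Its good rate function equals $\frac12\|h\|_{\mathcal H}^2$ at the canonical lift of $h\in\mathcal H$ and is infinite elsewhere. For $H=\frac12$, equations driven by $\mathbf W$ are Stratonovich equations (\cite{CQ},\cite[Chapters 13, 15, 17]{FV}).
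\end{itemize}
Extend the vector fields $(0,V_i)$ on $M\times N$ to compactly supported fields on a Euclidean space containing $M\times N$. The flow in (R1) preserves $M\times N$, as one sees by approximating $\mathbf W$ by smooth paths. It therefore defines a driving flow which depends continuously on $\mathbf W$. The map $\Phi_{s,t}$ and its first two derivatives together solve a rough equation with smooth fields, started at time $s$ from a fixed compact set. After a cut-off, the increment bound in (R1) gives (\ref{eq:H}) for small $t-s>0$. Time reversal gives it for small $s-t>0$, and boundedness gives it for the remaining pairs. So Condition (H$_\alpha$) holds. The solution driven by this flow is what we call the solution of (\ref{eq:main}).

\begin{thm}\label{thm:gauss}
Let $M,N$ be as in Theorem \ref{thm:main}, and let $V_1,\dots,V_k$ be smooth. For $\alpha>\frac14$, equation (\ref{eq:main}) has a unique global solution $u=\mathcal S(u_0,\mathbf W)$ for every smooth $u_0$ and every geometric $\alpha$-H\"older rough path $\mathbf W$. For every $T$, the map $\mathcal S$ is continuous with values in $\mathcal X_T=C([0,T];C^\infty(M,N))$. If $W$ is as in (R2), the following statements hold.
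\begin{enumerate}
\item[(i)] Outside one null set, the solution exists for all times and all smooth initial maps. In particular $u_0$ may depend on the whole path of $W$.
\item[(ii)] For fixed $u_0$, the solutions driven by the dyadic piecewise linear interpolations of $W$ converge to $u$ in probability in $\mathcal X_T$.
\item[(iii)] For fixed $u_0$, the solutions driven by $\varepsilon W$ satisfy a large deviation principle in $\mathcal X_T$ with speed $\varepsilon^{-2}$ and good rate function
\[
I(f)=\inf\big\{\tfrac12\|h\|_{\mathcal H}^2:\ h\in\mathcal H,\ \mathcal S(u_0,h)=f\big\}.
\]
\item[(iv)] For $H=\frac12$ and fixed $u_0$, $u$ is the unique adapted process, continuous in $C^\infty(M,N)$, which satisfies (\ref{eq:main}) at each $x\in M$ in the Stratonovich sense.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertions follow from Theorem \ref{thm:main} and the discussion above. Statements (i) and (ii) then follow from (R2). Statement (iii) follows from (R2) and the contraction principle, as in \cite{LQZ}.

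For (iv), $u_t$ is a continuous function of $\mathbf W|_{[0,t]}$, so it is adapted. The It\^o--Wentzell formula (\cite[Chapters 3, 4]{Ku}), applied to $u_t=\Phi_t(x,v_t)$, turns (\ref{eq:def}) into (\ref{eq:main}). Conversely, let $u$ solve the Stratonovich equation. The same formula for the inverse flow shows that $\Phi_{t,0}u_t$ satisfies the integrated form of (\ref{eq:def}), almost surely for each $x$. By continuity this holds almost surely for all $x$, and Lemma \ref{lem:local} gives uniqueness.
\end{proof}

Secondly, we show that the exponent $\frac14$ cannot be lowered. Let $\T=\R/2\pi\mathbb Z$.

\begin{thm}[Blow-up]\label{thm:blow}
Let $M=\T$, and let $N=\T^3$ with the flat metric. There are smooth fields $V_1,\dots,V_4$ with the following property. For every $\alpha\in(0,\frac14)$ there are a geometric $\alpha$-H\"older rough path and a smooth loop $u_0$ such that the maximal solution of (\ref{eq:main}) has $T_*=2$ and
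\[
\limsup_{t\uparrow2}\int_\T|\partial_xu_t|^2\,dx=\infty .
\]
\end{thm}

The mechanism is that an oscillation of period $p^{-2}$ and amplitude $p^{-2\alpha}$, acting on a component with gradient $p$, produces a drift of size $p^{2-4\alpha}$ in another component. For $\alpha<\frac14$ this is much larger than $p$, and the two components can then exchange roles.

Write $(a,b,c)$ for the coordinates of $\T^3$. Our loops are null-homotopic, so we regard their components as real functions on $\T$. Let $\beta$ be a smooth $2\pi$-periodic function with $\beta(b)=b$ for $|b|\leq1$. The four fields are
\[
V_\psi=\sin a\,\big(\partial_b+\psi(x)\beta(b)\partial_c\big),\qquad V'_\psi=\sin c\,\big(\partial_b+\psi(x)\beta(b)\partial_a\big),\qquad\psi\in\{\cos,\sin\}.
\]
If only $V_\psi$ is driven, by a smooth scalar path $\xi$, then (\ref{eq:main}) reads
\begin{equation}\label{eq:sys}
(\partial_t-\partial_x^2)a=0,\qquad(\partial_t-\partial_x^2)b=\dot\xi\sin a,\qquad(\partial_t-\partial_x^2)c=\dot\xi\,\psi\,\beta(b)\sin a .
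\end{equation}
We say that a function $f$ on $\T$ \emph{has size $p$} if $\|f\|_{L^1}\leq2p$ and $|\int f\psi|\geq p/10$ for at least one $\psi\in\{\cos,\sin\}$.

\begin{lem}\label{lem:step}
Let $\frac18\leq\alpha<\frac14$ and $\kappa=(1-4\alpha)/(2+2\alpha)$. There is $C_*\ge1$ with the following property. Let $0<\theta\leq\frac12$ and $p^\kappa\geq C_*\theta^{-9}$. Suppose that the data at time $0$ are smooth, $a$ has size $p$, $\|c\|_{L^1}\leq2p$ and $\|b\|_\infty\leq1-2\theta$. Then there are $\psi\in\{\cos,\sin\}$ and $\xi\in C_c^\infty((\theta,2\theta))$, with $\alpha$-H\"older seminorm bounded by an absolute constant, such that the solution of (\ref{eq:sys}) satisfies at time $2\theta$:
\[
c\text{ has size }p'\text{ for some }p'\geq p^{1+\kappa},\qquad\|a\|_{L^1}\leq2p',\qquad\|b\|_\infty\leq1-\theta .
\]
\end{lem}

\begin{proof}
In this proof the constants $C$ are absolute, and $C_*$ is taken large compared with them. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\T)$. Note that $\kappa\leq2\alpha$ and $2-2\alpha(2+\kappa)=1+2\kappa$.

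\step1 We choose $\xi$. Put $\Gamma=\theta^{-3}p$ and $f=\sin a$. On $[\theta,2\theta]$, heat kernel bounds give $|\partial_x^ja|\leq C\theta^{-(j+1)/2}p\leq C\Gamma$ for $1\leq j\leq4$. Therefore
\begin{equation}\label{eq:f}
|\partial_tf|\leq C\Gamma,\qquad|\partial_t^2f|+|\partial_t\partial_xf|\leq C\Gamma^2,\qquad|\partial_x^3f|\leq C\Gamma^3 .
\end{equation}
The first Fourier modes of $a$ decay like $e^{-t}$, so $\max a-\min a\geq p/C$ at each of these times. Moreover $\int|\partial_xf|\,dx\geq\int_{\min a}^{\max a}|\cos y|\,dy$, and $p$ is large. Hence
\begin{equation}\label{eq:flow}
\|\partial_xf\|\geq p/C\qquad\text{on }[\theta,2\theta].
\end{equation}
Choose $\delta\in[\frac12p^{-2-\kappa},p^{-2-\kappa}]$ with $\theta/\delta$ an integer, and put $\varepsilon=\delta^\alpha$. The hypothesis on $p$ gives
\begin{equation}\label{eq:par}
\delta\Gamma^2\leq1,\qquad\delta\Gamma^3\leq p,\qquad\varepsilon\leq p^{-\kappa}\leq\theta/C_* .
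\end{equation}
Fix once and for all a nonzero smooth $1$-periodic function $h$ which vanishes near the integers. Let $U(t)=\varepsilon\delta\,h(t/\delta)$ on $[\theta,2\theta]$ and $U=0$ elsewhere, and put $\xi=\dot U$. Then $|U|\leq C\varepsilon\delta$, $|\xi|\leq C\varepsilon$ and $|\dot\xi|\leq C\varepsilon/\delta$. In particular $|\xi(t)-\xi(s)|\leq C|t-s|^\alpha$.

\step2 We show that $b$ stays small. For $t\in[\theta,2\theta]$,
\[
b(t)=P_tb(0)+\int_\theta^tP_{t-r}f(r)\,\ddot U(r)\,dr .
\]
Let $t'$ be the largest multiple of $\delta$ in $[\theta,t-\delta]$, or $t'=\theta$ if there is none. The integral over $[t',t]$ is at most $C\varepsilon$ in absolute value. On $[\theta,t']$ we integrate by parts twice, and there are no boundary terms. By (\ref{eq:f}),
\[
\|\partial_r^2(P_{t-r}f(r))\|_\infty\leq C\big((t-r)^{-2}+\Gamma^2\big),
\]
so this part is at most $C\varepsilon\delta(\delta^{-1}+\Gamma^2)\leq C\varepsilon$. By (\ref{eq:par}), $\|b(t)\|_\infty\leq1-2\theta+C\varepsilon\leq1-\theta$. In particular $\beta(b)=b$ throughout.

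\step3 We bound $p':=\int_\theta^{2\theta}\|\partial_xb\|^2\,dt$ from below. Let $I=[i\delta,(i+1)\delta]\subset[\theta,2\theta]$ with $i$ an integer, and put $\zeta=\partial_xf(i\delta)$. By (\ref{eq:sys}),
\[
\frac d{dt}\langle\partial_xb,\zeta\rangle=\langle\partial_xb,\partial_x^2\zeta\rangle+\langle\partial_xf,\zeta\rangle\dot\xi .
\]
Multiplying by $U$ and integrating by parts over $I$, we get
\[
\|\zeta\|^2\int_I\xi^2\,dt=\int_I\langle\partial_xb,\,\xi\zeta+U\partial_x^2\zeta\rangle\,dt+\int_I\langle\partial_xf-\zeta,\zeta\rangle\,\dot\xi\,U\,dt .
\]
The left side is a fixed positive multiple of $\varepsilon^2\delta\|\zeta\|^2$. On $I$ we have $\|\partial_xf-\zeta\|\leq C\delta\Gamma^2\leq C$. So the last integral is at most $C\varepsilon^2\delta\|\zeta\|$, and by (\ref{eq:flow}) it can be absorbed into the left side. Also $\delta\|\partial_x^2\zeta\|\leq Cp\leq C\|\zeta\|$, so $\|\xi\zeta+U\partial_x^2\zeta\|\leq C\varepsilon\|\zeta\|$. The Cauchy--Schwarz inequality now gives $\int_I\|\partial_xb\|^2dt\geq\varepsilon^2\delta\|\zeta\|^2/C$. Summing over $I$,
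\[
p'\geq\theta\varepsilon^2p^2/C\geq\theta p^{1+2\kappa}/C\geq p^{1+\kappa}\geq C_*p .
\]

\step4 We choose $\psi$. The functions $a$ and $b$ do not depend on $\psi$, and $\cos^2+\sin^2=1$. So we can choose $\psi$ with $\int_\theta^{2\theta}\|\psi\,\partial_xb\|^2dt\geq p'/2$. From (\ref{eq:sys}) and $\beta(b)=b$,
\[
(\partial_t-\partial_x^2)\big(c-\tfrac12\psi b^2\big)=\psi(\partial_xb)^2+\partial_x(\psi'b^2)-\tfrac12\psi''b^2 .
\]
Since $|b|\leq1$, Duhamel's formula gives
\[
\Big\|c(2\theta)-P_{2\theta}c(0)-\int_\theta^{2\theta}P_{2\theta-r}\big(\psi(\partial_xb)^2\big)\,dr\Big\|_\infty\leq C .
\]
Using $P_t\psi=e^{-t}\psi$ and $p'\ge C_*p$, we conclude that
\[
\|c(2\theta)\|_{L^1}\leq2p+p'+C\leq2p',\qquad\int c(2\theta)\psi\,dx\geq\tfrac12e^{-\theta}p'-2p-C\geq p'/10 .
\]
Finally $\|a(2\theta)\|_{L^1}\leq2p\leq2p'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blow}]
Choose $\alpha'$ with $\max\{\alpha,\frac18\}<\alpha'<\frac14$. We apply Lemma \ref{lem:step} with exponent $\alpha'$, and enlarge $C_*$ so that $C_*^\kappa\geq2^9$. Put $\theta_j=2^{-j}$ for $j\geq1$. Start from $a=\frac12p_1\cos x$ and $b=c=0$, where $p_1^\kappa=C_*\theta_1^{-9}$.

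We use the lemma on consecutive intervals of length $2\theta_j$, which fill $[0,2)$. In odd steps we drive a field $V_\psi$. In even steps we exchange the roles of $a$ and $c$ and drive a field $V'_\psi$. The conclusion of each step gives the hypothesis of the next, because $\theta_j=2\theta_{j+1}$ and
\[
p_{j+1}^\kappa\geq p_j^\kappa\,(p_j^\kappa)^\kappa\geq2^9C_*\theta_j^{-9}=C_*\theta_{j+1}^{-9}.
\]
This defines a smooth path $W:[0,2)\to\R^4$, which we extend by $0$ for $t\geq2$.

On each interval $W$ moves along a single coordinate axis, and it vanishes at both ends. Its lift to the free nilpotent group of any step is therefore $\mathbf W_t=\exp(W_t)$, and we use the same formula for $t\ge2$. The Carnot--Carath\'eodory distance between $\mathbf W_s$ and $\mathbf W_t$ is $|W_t-W_s|$ if $s$ and $t$ lie in the same interval. Otherwise it is at most $|W_s|+|W_t|$, and $W$ vanishes somewhere between $s$ and $t$. In both cases it is at most $C|t-s|^{\alpha'}$. So $\mathbf W$ is a weakly geometric $\alpha'$-H\"older rough path, and hence a geometric $\alpha$-H\"older rough path (\cite[Chapter 8]{FV}).

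On $[0,2)$ the solution of (\ref{eq:main}) is the classical solution just constructed. At the start of the $j$-th interval one of its components has size $p_j$. An integration by parts then gives $\|\partial_xu\|\geq p_j/C$ at that time. Since $p_j\to\infty$, the theorem follows.
\end{proof}

\begin{rmk}
The dependence of the fields on $x$ is inessential. Add a fourth coordinate $e$ to the target, replace $\psi(x)$ by $\psi(e)$, and start from $e(x)=x$. This component never moves. So the same blow-up occurs for four vector fields on $\T^4$ which do not depend on $x$. Taking maps which depend on one variable only gives examples with $M=\T^n$ for every $n$.
\end{rmk}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:local}]
For $z$ in a tubular neighbourhood of $N$ and $\eta\in T_x^*M\otimes\R^\nu$, put
\[
B(t,x,z,\eta)=-\tr D^2\pi(z)(\eta,\eta)+g_{0,t}\big(x,\pi(z),D\pi(z)\eta\big).
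\]
Extend $B$ to all $z\in\R^\nu$ using a cut-off equal to one near $N$. By (\ref{eq:tau}) and Lemma \ref{lem:equiv}, solutions correspond to $N$-valued solutions of $\partial_tv=\Delta v+B(t,x,v,\nabla v)$. The function $B$ and all its derivatives in $(x,z,\eta)$ are jointly continuous. Locally uniformly, they depend continuously on $\Phi$.

For $t\leq1$ the operator $P_t:C^0\to C^1$ has norm at most $Ct^{-1/2}$. So the Duhamel map is a contraction on a ball of $C([t_0,t_0+\varepsilon];C^1(M,\R^\nu))$. For $t_0$ in a bounded interval, $\varepsilon$ depends only on a bound for the $C^1$ norm of the data and on local bounds for $B$ and its first derivatives. This gives existence, uniqueness, the continuation criterion and continuous dependence, all in $C^1$.

Next, $P_t:C^0\to C^{5/4}$ has norm at most $Ct^{-5/8}$, and $P_t:C^\mu\to C^{\mu+3/2}$ has norm at most $Ct^{-3/4}$ for $\mu=\frac14,\frac34,\frac54,\dots$. A bound on $v$ in $C^{\mu+1}$ gives a bound on $B(t,x,v,\nabla v)$ in $C^\mu$. Since $u_0$ is smooth, a $C^1$ bound on $[0,T]$ therefore yields bounds in $C^{5/4},C^{7/4},C^{9/4}$ and so on. By interpolation, continuity in time and continuous dependence hold in every $C^j$. In particular the equation holds classically.

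It remains to show that $v$ stays in $N$. As long as $v$ is near $N$, the function $\rho=v-\pi(v)$ satisfies
\[
(\partial_t-\Delta)\rho=g_{0,t}\big(x,\pi(v),D\pi(v)\nabla v\big)-D\pi(v)B .
\]
The right side is tangent to $N$ at $\pi(v)$, while $\rho$ is normal there. Hence $(\partial_t-\Delta)|\rho|^2=-2|\nabla\rho|^2\leq0$. Since $\rho$ vanishes at time $0$, it vanishes identically.
\end{proof}

\end{document}
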